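\documentclass[12pt]{scrartcl}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=false]{hyperref}
\addtokomafont{section}{\rmfamily}
\addtokomafont{subsection}{\rmfamily}
\usepackage{indentfirst}

\swapnumbers
\theoremstyle{plain}
\newtheorem{satz}{Theorem}[section]
\newtheorem{lem}[satz]{Lemma}
\newtheorem{kor}[satz]{Corollary}
\newtheorem{prop}[satz]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[satz]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\Ad}{\operatorname{Ad}}
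\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Cas}{\operatorname{Cas}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Sy}{\mathscr{S}}
\newcommand{\Nk}{\mathscr{N}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\bn}{\bar\nabla}
\newcommand{\Rc}{\mathring{R}}
\newcommand{\Rb}{\mathring{\bar R}}

\title{\rmfamily Stable Einstein metrics without continuous symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\footnotesize
\begin{center}\textbf{Abstract}\end{center}
\noindent
In infinitely many dimensions, we construct closed $2$-connected Einstein manifolds of positive scalar curvature with generic holonomy and finite isometry group. They are strictly stable for the Einstein-Hilbert action and dynamically stable under the Ricci flow. The manifolds are biquotients of $\SO(N)$ by $\SO(3)$, and the metrics are found by a perturbation argument whose small parameter is $1/N$.

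\textit{MSC (2020):} 53C25, 53C24, 53C35, 53E20.

\textit{Keywords:} Einstein metrics, Stability, Biquotients, Lichnerowicz Laplacian.
\end{abstract}

\section{Introduction}

The Einstein metrics on a closed manifold $M$ of dimension $n\geq3$ are the stationary points of the Einstein-Hilbert action $\int_M\scal_g\vol_g$ under variations that fix the volume. Suppose that $\Ric_g=Eg$. Once diffeomorphisms and conformal changes are discounted, only the trace-free and divergence-free symmetric $2$-tensors, or \emph{tt-tensors}, are left. On these, the Hessian of the action is a negative multiple of $\Delta_L-2E$, where $\Delta_L$ is the Lichnerowicz Laplacian. The metric is \emph{linearly stable} if this operator is nonnegative on tt-tensors, and \emph{strictly stable} if it is positive. A strictly stable metric is isolated in the Einstein moduli space \cite[Ch.~12]{Be}, and its conformal class is a local maximum of the Yamabe functional \cite{BWZ}.

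For $E>0$, stable metrics are hard to find. The symmetric case was settled by N.~Koiso \cite{Ko}, J.~Gasqui and H.~Goldschmidt \cite{GG}, U.~Semmelmann and G.~Weingart \cite{SW} and, in the last two cases, P.~Schwahn \cite{S1}.

\begin{satz}
A simply connected irreducible symmetric space of compact type is linearly stable unless it is $\Sp(k)$ or $\Sp(k)/\U(k)$ with $k\geq2$, or $\Sp(p+q)/(\Sp(p)\times\Sp(q))$ with $p\geq q\geq2$.
\end{satz}

Non-symmetric stable examples appeared only afterwards. The first was $E_7/\operatorname{PSO}(8)$ \cite{SSW}, and a finite list of further normal homogeneous spaces followed in \cite{S2}. We refer to \cite{SS} for a survey.

All these manifolds are homogeneous. In fact, even without asking for stability, the known constructions of positive Einstein metrics rest on a group action or on K\"ahler geometry. This is true of homogeneous metrics and bundle constructions \cite{Be,WZ}, of metrics of cohomogeneity one \cite{Bo,FH}, of Sasaki-Einstein metrics \cite{BGK} and of the recent toric metrics on four-manifolds \cite{Oz}. To the best of our knowledge, every closed simply connected Einstein manifold with $E>0$ in the literature has a nonzero Killing field or special holonomy. We show that neither is necessary, even for stable metrics.

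\begin{satz}\label{main}
For infinitely many $n$, there is a closed $2$-connected Einstein manifold $(M^n,g)$ with Einstein constant $E>0$ such that
\begin{enumerate}
\item the isometry group of $g$ is finite,
\item the holonomy group of $g$ is $\SO(n)$,
\item $g$ is strictly stable, and the first nonzero eigenvalue of the Laplacian on functions satisfies $\lambda_1>2E$.
\end{enumerate}
\end{satz}

The manifolds are biquotients, a class introduced in the study of sectional curvature \cite{GM,Es}. Two homomorphisms $\rho_1,\rho_2:\SO(3)\to\SO(N)$ define an isometric action
\begin{equation}\label{action}
y\cdot x=\rho_1(y)\,x\,\rho_2(y)^{-1}
\end{equation}
of $\SO(3)$ on $\SO(N)$, where $\SO(N)$ carries the bi-invariant metric $g_0$ with $\Ric=g_0$.

\begin{defn}
Let $\kappa\geq1$. The pair $(\rho_1,\rho_2)$ is \emph{$\kappa$-admissible} if $\rho_1$ is irreducible, $\rho_2$ is a sum of pairwise inequivalent irreducible representations of dimension at most $\kappa\sqrt N$, and the action \eqref{action} is free.
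\end{defn}

Theorem \ref{main} follows from the existence of admissible pairs and the next result.

\begin{satz}\label{biquot}
For every $\kappa$ there are constants $N_0$ and $C$ with the following property. Let $(M,\bar g)$ be the Riemannian quotient of $(\SO(N),g_0)$ by a $\kappa$-admissible pair, where $N\geq N_0$. Then $M$ carries a metric $g$ with
\[\Ric_g=g,\qquad\|g-\bar g\|_{C^2}\leq C/N.\]
This metric has no nonzero Killing fields, is strictly stable and satisfies $\lambda_1>2$.
\end{satz}

We have not computed $N_0$, and we do not claim that the isometry group is trivial.

The eigenvalue $\lambda_1$ matters for the Ricci flow. By a theorem of K.~Kr\"oncke \cite{Kr} (see also \cite[\S2.4]{SS}), a strictly stable Einstein metric with $\lambda_1>2E>0$ is \emph{dynamically stable}. This means that the normalized Ricci flow starting close enough to it stays close to it modulo diffeomorphisms.

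\begin{kor}
The metrics of Theorems \ref{main} and \ref{biquot} are dynamically stable under the Ricci flow.
\end{kor}

The proof turns the stability of the symmetric space $\SO(N)$ into an existence theorem. Since $\SO(3)$ is small compared with $\SO(N)$, the metric $\bar g$ is Einstein up to an error of order $1/N$. There are two obstacles to correcting it. First, the dimension grows as the error shrinks, and the constants of elliptic theory grow with it. We therefore solve the equation to arbitrarily high order in $1/N$ using polynomial tensor fields, for which the relevant estimates do not depend on $N$. After that, estimates that lose a fixed power of $N$ suffice. Second, the stability gap of $\SO(N)$ is itself only of order $1/N$. Here we use that the eigentensors responsible for this have small operator norm.

Several ingredients are borrowed. The Casimir description of $\Delta_L$ is the one used in \cite{Ko,S1}, and \cite{S2} compares $\Delta_L$ on homogeneous quotients with Casimir operators. Perturbation of almost Einstein metrics in a fixed dimension is a well-developed method \cite{Ye,An,FP}. Expansions in the inverse dimension are familiar in general relativity \cite{EH}. The use of a heat semigroup to obtain dimension-free bounds for polynomials comes from analysis on the discrete cube, see \cite{EI}.

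Section \ref{sec:prelim} sets up the gauged Einstein equation, and Section \ref{sec:diff} contains the harmonic analysis on $\SO(N)$. In Sections \ref{sec:biq} and \ref{sec:lin}, we compare the operators on the biquotient with those on the group. Theorem \ref{biquot} is proved in Section \ref{sec:einstein} and Theorem \ref{main} in Section \ref{sec:free}. The proofs of four general lemmas are deferred to the Appendix.

\section{Preliminaries}\label{sec:prelim}

Let $(M^n,\bar g)$ be closed and connected, with Levi-Civita connection $\bn$ and curvature $\bar R(X,Y)=[\bn_X,\bn_Y]-\bn_{[X,Y]}$. We use $\bar g$ to identify vectors with covectors and $2$-tensors with endomorphisms.The norm $|T|$ of a tensor is the square root of the sum of its squared components in an orthonormal frame $(e_a)$. The operator norm of an endomorphism is $|\cdot|_\op$. We set $\|T\|_\infty=\max|T|$ and $\|T\|_{C^j}=\sum_{i\leq j}\|\bn^iT\|_\infty$. All $L^p$ norms refer to probability measures. The following rule is used constantly: \emph{a contraction of indices between two different tensors has norm at most the product of their norms.} If a single index is contracted with an endomorphism, its operator norm suffices. The trace of a single tensor, in contrast, may cost a factor $\sqrt n$.

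We write $\{A,B\}=AB+BA$ and $X\odot Y=X\otimes Y+Y\otimes X$. For $v$ in the space $\Sy^2(M)$ of symmetric $2$-tensors, let $\Rb v=v^{ab}\bar R(\cdot,e_a)e_b$. Then $\Rb\bar g=\Ric_{\bar g}$. On an Einstein manifold, $\Delta_L-2E=\nabla^\ast\nabla-2\Rc$ on $\Sy^2(M)$.

Let $g=\bar g+h$ be a second metric with inverse $g^{ab}$. Put $\Gamma=\nabla^g-\bn$ and $W=g^{ab}\Gamma(e_a,e_b)$, and define the \emph{Einstein-DeTurck operator}
\[\Phi(h)=2\Ric_g-2g-\Lie_Wg.\]
With $z=\Ric_{\bar g}-\bar g$ and $\theta=\Id-(\Id+h)^{-1}$, the formula of \cite[Lemma~2.1]{Sh} reads
\begin{equation}\label{shi}
\Phi(h)=\bn^\ast\bn h+\theta^{ab}\bn^2_{ab}h+\{\Id+h,\;z-\Rb\theta\}-Q(h),
\end{equation}
where
\begin{align*}
Q(h)_{ij}=\tfrac12g^{ab}g^{pq}\big(&\bn_ih_{pa}\bn_jh_{qb}+2\bn_ah_{jp}\bn_qh_{ib}-2\bn_ah_{jp}\bn_bh_{iq}\\
&-2\bn_jh_{pa}\bn_bh_{iq}-2\bn_ih_{pa}\bn_bh_{jq}\big).
\end{align*}
In each term of $Q$, every contraction joins the two copies of $\bn h$, and each copy carries one free index. Hence even the trace norm of $Q(h)$ is bounded by an absolute multiple of $|\bn h|^2$, as long as $|h|\leq\frac12$.

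The first two general lemmas translate properties of $\Phi$ into geometry.

\begin{lem}\label{gauge}
Suppose that $\Phi(h)=0$ and that the operator
\[JY=-g^{ab}\big(\bn^2_{ab}Y+\bar R(Y,e_a)e_b\big)-g^{ac}g^{bd}(\Lie_Yg)_{cd}\,\Gamma(e_a,e_b)\]
on vector fields is injective. Then $W=0$, $\Ric_g=g$, and $g$ has no nonzero Killing fields.
\end{lem}

\begin{lem}\label{stabcrit}
In the situation of Lemma \ref{gauge}, suppose that
\[\im(d\Phi_h-\mu)+\R g=\Sy^2(M)\qquad\text{for all }\mu\leq0.\]
Then $g$ is strictly stable and $\lambda_1>2$.
\end{lem}

The other two are standard estimates in which we keep track of the dimension. In both, $n\geq3$, $\frac12\bar g\leq g\leq2\bar g$ and $\Lambda\geq1$. Divergence and norms refer to $\bar g$.

\begin{lem}\label{moser}
Suppose that $\Ric_{\bar g}\geq\frac12\bar g$. If $w>0$ is a smooth function with $\dv(g^{-1}dw)\geq-\Lambda w$, then $\max w\leq n^c\|w\|_{L^1}$, where $c$ depends only on $\Lambda$.
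\end{lem}

\begin{lem}\label{maxprinc}
Let $v$ be a tensor field and $\phi\geq0$ a constant such that
\[|g^{ab}\bn^2_{ab}\bn^iv|\leq\Lambda\Big(\phi+\sum_{l\leq i+1}|\bn^lv|\Big),\qquad i=0,1,2.\]
Then $\|v\|_{C^2}\leq C\Lambda^2(\phi+\|v\|_\infty)$ with an absolute constant $C$.
\end{lem}

From now on $N$ is odd and large. The symbols $O(\cdot)$ and $\lesssim$ hide constants that may depend on $\kappa$, on ranks of tensors, on numbers of derivatives and on degrees of polynomials, but \emph{never on $N$ or on the admissible pair}.

\section{Invariant differential operators on $\SO(N)$}\label{sec:diff}

Let $G=\SO(N)$ with $g_0(X,Y)=-\frac{N-2}4\tr(XY)$ on $\mathfrak g=\so(N)$. This is $-\frac14$ times the Killing form, so $\Ric=g_0$ and $|\ad X|=2|X|$. Moreover $|\ad X|_\op\leq2|X|_\op$, where $X$ is regarded as an $N\times N$-matrix on the right.

We trivialize all tensor bundles by left translation. Then
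\[\nabla_Y=\partial_Y+\tfrac12\ad Y,\qquad\Rc v=-\tfrac14v^{ab}\ad e_a\ad e_b.\]
For a tensor field $T$ on $G$, we abbreviate $|T|_j=\sum_{i\leq j}|\nabla^iT|$.

On tensors of rank $r$ we have $\Delta_L=\nabla^\ast\nabla+q(R)$, where $q(R)=-\frac14\sum_a(\ad e_a)^2$ satisfies $0\leq q(R)\leq r^2$. On symmetric $2$-tensors $q(R)=2-2\Rc$, and so $|\Rc v|\leq|v|$. The next statement is the Casimir formula for symmetric spaces \cite[Section~3]{S1}, specialized to $G$.

\begin{prop}\label{casimir}
We have $\Delta_L=\frac12(\Cas_\ell+\Cas_r)$, where $\Cas_\ell$ and $\Cas_r$ are the Casimir operators of the left and right translations on tensor fields. On the isotypic component of the $G\times G$-module $V_\lambda\otimes V_{\lambda'}$, it acts by
\[\frac{\omega(\lambda)+\omega(\lambda')}{N-2},\qquad\omega(\lambda)=\sum_i\lambda_i(\lambda_i+N-2i).\]
Here the highest weights are partitions with at most $(N-1)/2$ parts.
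\end{prop}

This has two consequences. First, $e^{-t\Delta_L}$ is an average of pullbacks by isometries, so it does not increase $\|\cdot\|_\infty$. Second, $\Delta_L$ commutes with $\nabla$. Together with $q(R)\geq0$, this gives
\begin{equation}\label{riesz}
\|\nabla T\|^2_{L^2}\leq(\Delta_LT,T)_{L^2},\qquad\|\nabla^2T\|_{L^2}\leq\|\Delta_LT\|_{L^2}.
\end{equation}

A tensor field is \emph{polynomial of degree at most $D$} if its components in the left trivialization are such polynomials in the entries of $x\in G$. This class is preserved by translations, by $\nabla$ and by $\Delta_L$.

\begin{lem}\label{poly}
Let $T$ be polynomial of rank $r$ and degree at most $D$, and let $\varphi\in C^\infty(\R)$ be fixed. Then
\[\|\varphi(\Delta_L)T\|_\infty\lesssim\|T\|_\infty,\qquad\|\nabla^jT\|_\infty\lesssim\|T\|_\infty,\]
with constants depending only on $r$, $D$, $\varphi$ and $j$.
\end{lem}
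\begin{proof}
Only weights with $|\lambda|,|\lambda'|\leq D+2r$ occur in $T$. By Proposition \ref{casimir}, the corresponding eigenvalues $t_i$ are bounded in number and in size, independently of $N$. Let $f$ be the polynomial that interpolates $s\mapsto\varphi(-\log s)$ at the distinct points $e^{-t_i}$. Then $\varphi(\Delta_L)T=f(e^{-\Delta_L})T$. The coefficients of $f$ in Newton's form are divided differences of a fixed smooth function on a fixed compact interval, hence bounded. Each factor $e^{-\Delta_L}-e^{-t_i}$ has norm at most $2$ for $\|\cdot\|_\infty$. This proves the first estimate.

For the second, we use
\[|\nabla T|^2=\langle\Delta_LT-q(R)T,T\rangle-\tfrac12\Delta_L|T|^2\]
and apply the first estimate to $T$ and to the polynomial function $|T|^2$. The case $j>1$ follows by induction.
\end{proof}

\section{The biquotient $\SO(N)/\!/\SO(3)$}\label{sec:biq}

Fix a $\kappa$-admissible pair and let $(M^n,\bar g)$ be the quotient, so that $n<N^2$. The word \emph{invariant} will refer to the action \eqref{action}.

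Rescale the standard basis of $\so(3)$ so that its images $A_1,A_2,A_3$ under $d\rho_1$ are orthonormal, and let $B_1,B_2,B_3$ be its images under $d\rho_2$. In the irreducible representation of dimension $d$, a standard basis element has eigenvalues $\mathrm ik$ with $|k|\leq(d-1)/2$. The scaling factor is therefore $O(N^{-2})$, and
\[|A_\alpha|_\op=O(N^{-1}),\qquad|B_\alpha|_\op=O(N^{-3/2}),\qquad|B_\alpha|=O(N^{-1/2}).\]
Put $\tilde A_\alpha(x)=\Ad_{x^{-1}}A_\alpha$. The orbits are spanned by the Killing fields $X_\alpha=\tilde A_\alpha-B_\alpha$, which satisfy
\[\nabla X_\alpha=\tfrac12\ad Z_\alpha\quad\text{with }Z_\alpha=\tilde A_\alpha+B_\alpha,\qquad\nabla^\ast\nabla X_\alpha=X_\alpha.\]
Let $\gamma_{\alpha\beta}=\langle X_\alpha,X_\beta\rangle$, with inverse $\gamma^{\alpha\beta}$. Repeated Greek indices are summed. The gradient of $\langle\tilde A_\alpha,B_\beta\rangle$ is $\pm[\tilde A_\alpha,B_\beta]$. Hence
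\begin{equation}\label{basic}
\begin{gathered}
|\ad X_\alpha|_\op+|\nabla X_\alpha|_\op=O(N^{-1}),\\
\gamma_{\alpha\beta}=\delta_{\alpha\beta}+O(N^{-1/2}),\qquad|d\gamma_{\alpha\beta}|=O(N^{-3/2}).
\end{gathered}
\end{equation}
The horizontal projection is $p=\Id-\gamma^{\alpha\beta}X_\alpha\otimes X_\beta$. By Lemma \ref{poly}, all derivatives of positive order of $X_\alpha$, $\gamma^{\alpha\beta}$ and $p$ are $O(1)$.

Let $P$ apply $p$ to every slot of a tensor. Tensor fields on $M$ are the same as invariant tensor fields on $G$ with $PT=T$. For these, $\bn T=P\nabla T$. In particular, $\|PT\|_{C^j}\lesssim\max|T|_j$ for every invariant $T$.

\subsection{The spectrum on invariant tensors}

For a trace-free symmetric $N\times N$-matrix $K$, let $u_K$ be the left-invariant symmetric $2$-tensor given by the endomorphism $Y\mapsto KY+YK$ of $\mathfrak g$. Define
\[\Nk=\{u_K\mid K\text{ commutes with }\rho_2(\SO(3))\},\]
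and let $\Pi$ be the $L^2$-orthogonal projection onto $\Nk$. Elements of $\Nk$ have constant norm, so $\|\Pi T\|_\infty\leq\|T\|_{L^2}$. If $K$ has eigenvalues $k_i$, then $u_K$ has eigenvalues $k_i+k_j$, $i<j$. Thus $|u_K|^2=(N-2)\sum k_i^2$ and
\begin{equation}\label{opsmall}
|u|_\op\lesssim N^{-1/2}|u|\qquad\text{for }u\in\Nk.
\end{equation}

\begin{lem}\label{spectrum}
On invariant symmetric $2$-tensors, $L:=\Delta_L-2$ equals $-2$ on $\R g_0$ and $\frac4{N-2}$ on $\Nk$. It is at least $\frac12$ on the orthogonal complement of these spaces. On invariant $1$-forms, $\Delta_L-2=\nabla^\ast\nabla-1\geq\frac12$.
\end{lem}
\begin{proof}
The box in row $i$ and column $j$ of $\lambda$ contributes $N+2j-2i-1>0$ to $\omega(\lambda)$. If $|\lambda|+|\lambda'|\geq3$, the eigenvalue of $\Delta_L$ is therefore at least $3(N-5)/(N-2)\geq\frac52$.

Now let $|\lambda|+|\lambda'|\leq2$. Write $V_1,V_2$ for $\R^N$ with the actions $\rho_1,\rho_2$. If $\lambda\neq0$, then $V_\lambda\otimes V_{\lambda'}$ restricts to one of $V_1$, $\Lambda^2V_1$, $\Sym^2_0V_1$ and $V_1\otimes V_2$. None of these has an invariant vector, since $V_1$ is absolutely irreducible and does not occur in $V_2$.

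If $\lambda=0$, the tensor is left-invariant. For $1$-forms we get $\Lambda^2V_2$. This has no invariant vector, because the summands of $V_2$ are absolutely irreducible and inequivalent. For symmetric $2$-tensors we use
\[\Sym^2\mathfrak g=\R\oplus\Sym^2_0\R^N\oplus\Lambda^4\R^N\oplus V_{(2,2)}.\]
The first two summands give $\R g_0$ and $\Nk$. On the latter, $\Delta_L=2N/(N-2)$.
\end{proof}

\subsection{Comparison with the group}

An invariant $1$-form or symmetric $2$-tensor $T$ can be written as
\begin{equation}\label{split}
T=PT+X_\alpha\odot w_\alpha,
\end{equation}
where $X_\alpha\odot w_\alpha$ means $w_\alpha X_\alpha$ in the first case. The $w_\alpha$ are linear combinations of the $X_\beta\lrcorner T$ and $T(X_\beta,X_\delta)X_\varepsilon$, with coefficients polynomial in the entries of $\gamma^{-1}$. Hence $|w|_j\lesssim|T|_j$. If $T=u\in\Nk$, then Lemma \ref{poly} applied to $X_\beta\lrcorner u$, together with \eqref{opsmall}, gives
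\begin{equation}\label{wsmall}
|w|_2+|u-Pu|_2\lesssim N^{-1/2}|u|.
\end{equation}

\begin{lem}\label{compare}
For $T$ as in \eqref{split},
\begin{align*}
|P\nabla^2PT-\bn^2PT|&\lesssim N^{-1}|T|,\\
|P\nabla^\ast\nabla T-\bn^\ast\bn PT|&\lesssim N^{-3/2}|T|_1+N^{-1}|w|_1.
\end{align*}
\end{lem}
\begin{proof}
Both $X_\alpha$ and $\nabla^\ast\nabla X_\alpha$ are vertical. Therefore
\[P\nabla^\ast\nabla(X_\alpha\odot w_\alpha)=-2\sum_aP(\nabla_{e_a}X_\alpha\odot\nabla_{e_a}w_\alpha),\]
which is $O(N^{-1})|\nabla w|$ by \eqref{basic}. So we may assume that $T=PT$.

Invariance gives $\nabla_{X_\alpha}T=(\nabla X_\alpha)_\ast T$, where the asterisk is the action of a skew endomorphism on tensors. Horizontality gives $X_\alpha\lrcorner\nabla_YT=-(\nabla_YX_\alpha)\lrcorner T$. Thus $\nabla T-\bn T$ is a sum of boundedly many terms, each obtained by placing some $X_\alpha$ in one slot and a tensor field $F$ with $|F|\lesssim N^{-1}|T|$ in the others.

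We apply $P\nabla$ to this difference. Only the terms in which the derivative falls on $X_\alpha$ survive, and the first estimate follows. Next we take the trace over the two derivative slots. A term with $X_\alpha$ in the derivative slot of $\nabla T$ contributes nothing, because $p(\nabla X_\alpha)p$ is skew. In the other terms, $\nabla X_\alpha$ is contracted with one index of $F$, which gives $O(N^{-2})|T|$.

It remains to bound the vertical part of the trace of $\nabla^2T$. Since $\nabla_{X_\alpha}\nabla X_\beta=R(X_\alpha,X_\beta)$ is skew in $\alpha,\beta$, this part is
\[\gamma^{\alpha\beta}\nabla^2_{X_\alpha,X_\beta}T=\gamma^{\alpha\beta}(\nabla X_\alpha)_\ast(\nabla X_\beta)_\ast T-\nabla_VT,\]
where $V=\gamma^{\alpha\beta}\nabla_{X_\alpha}X_\beta=-\frac12\gamma^{\alpha\beta}\grad\gamma_{\alpha\beta}$. By \eqref{basic}, it is $O(N^{-3/2})|T|_1$.
\end{proof}

\begin{lem}\label{error}
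For $v\in\Sy^2(M)$ we have $|\Rb v-P\Rc v|\lesssim N^{-2}|v|$. The tensor $z=\Ric_{\bar g}-\bar g$ satisfies
\[|z|_\op=O(N^{-2}),\qquad|z|=O(N^{-1}),\qquad|\Pi z|=O(N^{-2}).\]
\end{lem}
\begin{proof}
Let $\Omega_\alpha=p(\nabla X_\alpha)p$. O'Neill's formula \cite[9.28]{Be} gives
\[\Rb v=P\Rc v-3\gamma^{\alpha\beta}\Omega_\alpha v\Omega_\beta,\]
and in particular
\[z=\gamma^{\alpha\beta}\big(\tfrac14p\ad X_\alpha\ad X_\beta\,p-3\Omega_\alpha\Omega_\beta\big).\]
The first three estimates now follow from \eqref{basic} and $n<N^2$.

For the last one, note that $\Id-p$ has rank three. Deleting all factors $p$ therefore changes $z$ by $O(N^{-2})$. Schur orthogonality gives
\[\|\langle\tilde A_\alpha,B_\beta\rangle\|_{L^2}=|B_\beta|/\sqrt{\dim G},\]
so $\|\gamma^{\alpha\beta}-\delta_{\alpha\beta}\|_{L^2}=O(N^{-1})$. Up to an error $O(N^{-2})$ in $L^2$, we may thus replace $z$ by
\[\sum_\alpha\big(\tfrac14(\ad X_\alpha)^2-\tfrac34(\ad Z_\alpha)^2\big)=-\sum_\alpha\big(\tfrac12(\ad\tilde A_\alpha)^2+\{\ad\tilde A_\alpha,\ad B_\alpha\}+\tfrac12(\ad B_\alpha)^2\big).\]
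Elements of $\Nk$ are constant and trace-free. On the right, the average over $G$ of the first term is a multiple of the identity, and that of the second term is zero. Both are thus annihilated by $\Pi$. The third term has norm at most $|\ad B_\alpha|_\op|\ad B_\alpha|=O(N^{-2})$.
\end{proof}

\section{The linearized Einstein operator}\label{sec:lin}

In this section we fix a constant $C_0$, on which implied constants may depend. We call $h\in\Sy^2(M)$ \emph{small} if $\|h\|_{C^2}\leq C_0/N$. For an invariant symmetric $2$-tensor $u$ on $G$, put
\[S_hu=PLu-d\Phi_h(Pu).\]
The first estimate below is of the same order as the eigenvalue of $L$ on $\Nk$, and would not suffice on its own. The second supplies the missing factor.

\begin{lem}\label{Slemma}
Let $h$ be small. Then $|S_hu|\lesssim N^{-1}|u|_2$ pointwise. If $u\in\Nk$, then $|\Pi S_hu|\lesssim N^{-3/2}|u|$.
\end{lem}
\begin{proof}
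Write $v=Pu$. By \eqref{shi}, $d\Phi_0(v)=\bn^\ast\bn v-2\Rb v+\{z,v\}$. With $w$ as in \eqref{split},
\[\Rc(u-v)=-\tfrac14\{\ad X_\alpha,\ad w_\alpha\}=O(N^{-1})|w|.\]
Lemmas \ref{compare} and \ref{error} therefore yield
\[|S_0u|\lesssim N^{-3/2}|u|_1+N^{-1}|w|_1.\]
In view of \eqref{wsmall}, this proves both claims for $h=0$.

It remains to consider $S_0u-S_hu=(d\Phi_h-d\Phi_0)(v)$. The operator $\Rb$ has bounded norm, and the nonlinear terms of \eqref{shi} involve no trace of a single tensor. So this difference is $O(N^{-1})|u|_2$, which proves the first claim. More precisely, up to an error $O(N^{-2})|u|_2$ it equals
\begin{equation}\label{bilinear}
h^{ab}\bn^2_{ab}v+v^{ab}\bn^2_{ab}h+2\Rb\{h,v\}-\{h,\Rb v\}-\{v,\Rb h\}+\bn h\ast\bn v,
\end{equation}
where the last term is the polarization of the quadratic part of $-Q$.

Let $u,u'\in\Nk$ have norm one, and put $v'=Pu'$. We show that the $L^2$ product on $G$ of each term of \eqref{bilinear} with $v'$ is $O(N^{-3/2})$. This will finish the proof, since \eqref{bilinear} is horizontal. Recall that $|u|_2,|u'|_2=O(1)$, while $u,u',v,v'$ have operator norm $O(N^{-1/2})$.

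The third term of \eqref{bilinear} has norm $\lesssim|h||v|_\op$. The last three terms have trace norm $O(N^{-1})$, so their pairing with $v'$ is $\lesssim N^{-1}|v'|_\op$.

For the first term, Lemma \ref{compare} and \eqref{wsmall} give
\[h^{ab}\langle\bn^2_{ab}v,v'\rangle=h^{ab}\langle\nabla^2_{ab}u,u'\rangle+O(N^{-3/2}).\]
The $1$-form $\langle\nabla u,u'\rangle$ is left-invariant and hence Killing. The main term thus equals $-h^{ab}\langle\nabla_au,\nabla_bu'\rangle$. Since $\nabla_Yu=\frac12[\ad Y,u]$ has norm at most $2|Y||u|_\op$, it is bounded by $2|u|_\op|h||\nabla u'|=O(N^{-3/2})$.

For the second term, we use $\bn^2h=P\nabla(\bn h)$ and integrate by parts on $G$:
\[\int_Gv^{ab}\langle\bn^2_{ab}h,v'\rangle=-\int_G\Big(v^{ab}\langle\bn_bh,\nabla_av'\rangle+\langle\bn_{p\dv v}h,v'\rangle\Big).\]
The first integrand is $\lesssim|v|_\op|\bn h|$. For the other one, note that $\dv u=0$, because $u$ is left-invariant and $\tr(u\ad Y)=0$ for all $Y$. Hence
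\[p\dv v=-p\big(\nabla_{X_\alpha}w_\alpha+\nabla_{w_\alpha}X_\alpha\big),\]
which is $O(N^{-1/2})$ by \eqref{wsmall}.
\end{proof}

The two estimates combine in a weighted norm. Let $\|\cdot\|$ stand for either $\|\cdot\|_\infty$ or $\|\cdot\|_{L^2}$, and define
\[\nu(F)=\|F\|+N^{1/2}|\Pi F|.\]

\begin{kor}\label{contract}
Let $S$ be an average of operators $S_h$ with $h$ small, and let $F$ be an invariant symmetric $2$-tensor. In the case of $\|\cdot\|_\infty$, assume that $F$ is polynomial of bounded degree. Then
\[\big\||L^{-1}F|_2\big\|\lesssim\|F\|+N|\Pi F|,\qquad\nu(SL^{-1}F)\lesssim N^{-1/2}\nu(F).\]
\end{kor}
\begin{proof}
Write $L^{-1}F=\frac{N-2}4\Pi F+u^\perp$ with $\Pi u^\perp=0$. Then $\||u^\perp|_2\|\lesssim\|F\|$. In $L^2$, this follows from Lemma \ref{spectrum} and \eqref{riesz}. For polynomials it follows from Lemmas \ref{spectrum} and \ref{poly}, using a function $\varphi$ that vanishes near $2$ and equals $1/(t-2)$ at $t=0$ and for $t\geq\frac52$. This gives the first estimate. By Lemma \ref{Slemma},
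\[\|SL^{-1}F\|\lesssim|\Pi F|+N^{-1}\|F\|,\qquad|\Pi SL^{-1}F|\lesssim N^{-1/2}|\Pi F|+N^{-1}\|F\|,\]
which gives the second.
\end{proof}

The Haar measure of $G$ induces a measure on $M$ whose density with respect to $\vol_{\bar g}$ is proportional to $\sqrt{\det\gamma}=1+O(N^{-1/2})$. Thus $L^2$ norms on $G$ and on $M$ agree up to a factor of at most $2$.

\begin{prop}\label{invert}
For large $N$, the following hold.
\begin{enumerate}
\item An average $\mathcal A$ of operators $d\Phi_h$ with $h$ small is bijective on $\Sy^2(M)$, and $\|\mathcal A^{-1}f\|_{L^2}\lesssim N\|f\|_{L^2}$.
\item If $h$ is small and $g=\bar g+h$, then $\im(d\Phi_h-\mu)+\R g=\Sy^2(M)$ for all $\mu\leq0$.
\item If $h$ is small, the operator $J$ of Lemma \ref{gauge} is injective.
\end{enumerate}
\end{prop}
\begin{proof}
All these operators have a definite scalar principal symbol, so they are elliptic of index zero.

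1. Let $S$ be the corresponding average of the $S_h$, and let $f\in\Sy^2(M)$. By Corollary \ref{contract}, the operator $1-SL^{-1}$ is invertible on invariant $L^2$ tensors by a Neumann series in the norm $\nu$. Then $k=L^{-1}(1-SL^{-1})^{-1}f$ lies in $H^2$ and solves $(L-S)k=f$. Moreover
\[\|k\|_{L^2}\lesssim N^{1/2}\nu(f)\lesssim N\|f\|_{L^2}.\]
Applying $P$ gives $\mathcal A(Pk)=f$, and $Pk$ is smooth by elliptic regularity. So $\mathcal A$ is surjective. It is then bijective, with the stated bound.

2. Put $\ell(k)=3(k,g_0)_{L^2}/\dim G$ and define
\[L'k=Lk+\ell(k)g_0,\qquad S'k=S_hk-\ell(k)h.\]
Then $L'$ equals $\frac4{N-2}$ on $\Nk$ and is at least $\frac12$ on its complement. The functional $\ell$ vanishes on $\Nk$, and $|\ell(k)h|\lesssim N^{-2}\|k\|_{L^2}$. The $L^2$ case of Corollary \ref{contract} therefore holds with the same proof for $L'-\mu$ and $S'$, uniformly in $\mu\leq0$. As before, we solve $(L'-\mu-S')k=f$ and apply $P$. This gives
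\[(d\Phi_h-\mu)Pk+\ell(k)g=f.\]

3. We have $g^{ab}\bar R(\cdot,e_a)e_b=\Id+z-\Rb\theta$ and $|\Gamma|=O(N^{-1})$. By Lemmas \ref{compare} and \ref{error}, the operator
\[S''Y=P(\nabla^\ast\nabla-1)Y-JPY\]
on invariant vector fields satisfies $|S''Y|\lesssim N^{-1}|Y|_2$. By Lemma \ref{spectrum} and \eqref{riesz}, $\nabla^\ast\nabla-1-S''$ is invertible from $H^2$ to $L^2$. Applying $P$ shows that $J$ is surjective, hence injective.
\end{proof}

\section{Einstein metrics on the biquotient}\label{sec:einstein}

We first solve the equation $\Phi(h)=0$ to arbitrary order in $1/N$.

\begin{prop}\label{formal}
There is a constant $C_1$ such that for every $j$ and every $N\geq N(j)$, there is $h_j\in\Sy^2(M)$ with
\[\|h_j\|_{C^2}\leq C_1/N,\qquad\|h_j\|_{C^5}\leq1,\qquad\|\Phi(h_j)\|_\infty\leq N^{-j/2}.\]
\end{prop}
\begin{proof}
For an invariant symmetric $2$-tensor $k$ on $G$, define
\[\Psi(k)=(1-P)Lk+\Phi(Pk).\]
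Then $P\Psi(k)=\Phi(Pk)$ and $d\Psi_k=L-S_{Pk}$.

Suppose that $k$ is polynomial of bounded degree with $\|k\|_\infty=O(N^{-1})$. We claim that for each fixed $s$, there is an invariant symmetric polynomial tensor of bounded degree that differs from $\Psi(k)$ by $O(N^{-s})$. Indeed, use \eqref{shi}, the relation $\bn=P\nabla$ and O'Neill's formula. They express $\Psi(k)$ as a sum of boundedly many contractions of boundedly many factors. Each factor is $\gamma^{-1}$, or $(\Id+Pk)^{-1}$, or a polynomial tensor of bounded degree whose norm is at most a fixed power of $N$. We replace $(\Id+Pk)^{-1}$ and then $\gamma^{-1}$ by sufficiently long partial sums of their Neumann series, whose ratios are $O(N^{-1/2})$. Symmetrizing and averaging over $\SO(3)$ proves the claim.

Now let $k_0=0$. Given $k_j$, choose such a polynomial $F_j=\Psi(k_j)+O(N^{-2-j/2})$ and put
\[k_{j+1}=k_j-L^{-1}F_j.\]
We show by induction, with $\nu$ formed from $\|\cdot\|_\infty$ and constants depending on $j$, that
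\begin{equation}\label{induction}
\|k_j\|_\infty=O(N^{-1}),\qquad\nu(\Psi(k_j))=O(N^{-1-j/2}).
\end{equation}
For $j=0$ this follows from Lemma \ref{error}, since $\Psi(0)=2z$.

Assume \eqref{induction}. Then $\nu(F_j)=O(N^{-1-j/2})$. For $j=0$ we also have $|\Pi F_0|=O(N^{-2})$ by Lemma \ref{error}. The first estimate of Corollary \ref{contract} gives
\begin{equation}\label{increments}
\|k_{j+1}-k_j\|_\infty=\begin{cases}O(N^{-1}),&j=0,\\O(N^{-(j+1)/2}),&j\geq1.\end{cases}
\end{equation}
By Lemma \ref{poly}, $Pk$ is small for all $k$ on the segment from $k_j$ to $k_{j+1}$, with some $C_0$ depending on $j$. Let $S$ be the average of $S_{Pk}$ over this segment. Then
\[\Psi(k_{j+1})=\big(\Psi(k_j)-F_j\big)+SL^{-1}F_j.\]
Both terms have $\nu$-norm $O(N^{-1-(j+1)/2})$, the second one by Corollary \ref{contract}. This completes the induction.

Set $h_j=Pk_j$. By Lemma \ref{poly}, the bounds \eqref{increments} also hold for derivatives. Only the first two increments are of order $1/N$, and all later ones are $O(N^{-3/2})$. So $C_1$ can be chosen independently of $j$.
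\end{proof}

Next we pass to an exact solution. This step loses powers of $N$, and the point is that the loss does not depend on $j$.

\begin{prop}\label{exact}
For large $N$, there is $h\in\Sy^2(M)$ with $\Phi(h)=0$ and $\|h\|_{C^2}\leq(C_1+1)/N$.
\end{prop}
\begin{proof}
Take $C_0=C_1+1$ in the definition of smallness. Let $j$ be chosen later, let $N\geq N(j)$, and put $f=\Phi(h_j)$. We may assume that $f\neq0$. The letter $c$ denotes exponents that may change from line to line but depend on neither $j$ nor $N$. We consider the equations
\begin{equation}\label{path}
\Phi(h_j+v)=(1-t)f,\qquad t\in[0,1].
\end{equation}
We claim that if $j$ is large enough, every smooth solution with $\|v\|_{C^2}\leq N^{-1}$ satisfies $\|v\|_{C^2}\leq N^{-2}$.

Let $v$ be such a solution. Then $h_j+sv$ is small for $s\in[0,1]$, and
\[\Big(\int_0^1d\Phi_{h_j+sv}\,ds\Big)v=-tf.\]
Proposition \ref{invert} gives $\|v\|_{L^2}\lesssim N\|f\|_\infty$.

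Let $g=\bar g+h_j+v$. By \eqref{shi}, equation \eqref{path} has the form
\begin{equation}\label{quasi}
g^{ab}\bn^2_{ab}v=tf+\mathcal R(v,\bn v),\qquad|\mathcal R(v,\bn v)|\lesssim|v|+|\bn v|.
\end{equation}
Here $\mathcal R$ is a smooth fibrewise map, built from $\Rb$, $z$ and the $2$-jet of $h_j$, with $\mathcal R(0,0)=0$. Moreover $|\dv g^{-1}|\leq\sqrt n\,|\bn g^{-1}|\lesssim1$. The function $w=|v|^2+\|f\|_\infty^2$ therefore satisfies
\[\dv(g^{-1}dw)\geq|\bn v|^2-C|v|\big(|v|+|\bn v|+|f|\big)\geq-\Lambda w,\]
where $C$ and $\Lambda$ depend only on $\kappa$ and $C_0$. Since $\Ric_{\bar g}\geq\frac12\bar g$ by Lemma \ref{error}, Lemma \ref{moser} yields $\|v\|_\infty\leq N^c\|f\|_\infty$.

By O'Neill's formula, $\|\bar R\|_{C^3}\leq N^c$. We differentiate \eqref{quasi} up to twice and commute derivatives. Each resulting term is at most linear in $\bn^3v$, and we have $\|v\|_{C^2}\leq1$ and $\|h_j\|_{C^5}\leq1$. Hence Lemma \ref{maxprinc} applies with $\Lambda=N^c$ and $\phi=\|f\|_{C^2}$. It gives $\|v\|_{C^2}\leq N^c\|f\|_{C^2}$.

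Finally, Taylor's formula along geodesics shows that every tensor field satisfies
\[\|\bn T\|_\infty\leq2\sqrt n\,\|T\|_\infty^{1/2}\|\bn^2T\|_\infty^{1/2}.\]
We apply this to $f$ and to $\bn f$, using $\|f\|_{C^3}\leq N^c$. This gives $\|f\|_{C^2}\leq N^{c-j/8}$, and so $\|v\|_{C^2}\leq N^{c-j/8}$. The claim follows once we fix $j\geq8(c+2)$.

From here on $N$ is fixed, so constants no longer matter. Let $I$ be the set of $t\in[0,1]$ for which \eqref{path} has a smooth solution with $\|v\|_{C^2}\leq N^{-2}$. It contains $0$. It is closed by the Schauder estimates for \eqref{quasi} and elliptic regularity. It is open by Proposition \ref{invert}, the implicit function theorem in $C^{2,\alpha}$, and the claim. Thus $1\in I$, and $h=h_j+v$ is the desired solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{biquot}]
Let $g=\bar g+h$ with $h$ as in Proposition \ref{exact}. By the third part of Proposition \ref{invert} and Lemma \ref{gauge}, $\Ric_g=g$ and $g$ has no nonzero Killing fields. By the second part and Lemma \ref{stabcrit}, $g$ is strictly stable and $\lambda_1>2$.
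\end{proof}

\section{Free actions of $\SO(3)$}\label{sec:free}

For odd $d$, let $U_d$ be the irreducible real representation of $\SO(3)$ of dimension $d$. Choose an integer $m>12$ with
\[m\equiv5\pmod{2\cdot5\cdot11\cdot17\cdot19\cdot23\cdot41}\]
and put $N=m^2-34$. Let $\rho_1$ and $\rho_2$ be the representations on
\[V_1=U_N,\qquad V_2=\bigoplus_{\substack{d<2m\text{ odd}\\d\neq11,\,23}}U_d.\]
Both have dimension $N$, and $N\equiv7\pmod8$.

\begin{lem}\label{free}
The pair $(\rho_1,\rho_2)$ is $3$-admissible, and the quotient $M$ is $2$-connected.
\end{lem}
\begin{proof}
Only freeness is in question for admissibility. A nontrivial stabilizer contains a rotation $y$ of prime order $q$, and then $\rho_1(y)$ is conjugate to $\rho_2(y)$. We show that their traces differ.

If $q=2$, the trace on $U_d$ is $(-1)^{(d-1)/2}$. So the traces on $V_1$ and $V_2$ are $-1$ and $3$.

Let $q$ be odd. The trace of $y$ on $U_d$ is $[d]/[1]$, where $[d]=\zeta^d-\zeta^{-d}$ for a suitable primitive $q$-th root of unity $\zeta$. The numbers $[1],[3],\ldots,[q-2]$ are linearly independent over $\mathbb Q$. Every $[d]$ is zero or, up to sign, one of them. Choose $r\equiv\pm m\pmod q$ with $0\leq r\leq(q-1)/2$. The sum $[1]+[3]+\ldots+[2m-1]=[m]^2/[1]$ depends only on $r$. Equality of the traces would therefore mean
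\begin{equation}\label{traces}
[1]+[3]+\ldots+[2r-1]=[11]+[23]+[r^2-34].
\end{equation}
This is impossible for $r\geq4$, by linear independence. It is also impossible for $q=3$: the left side is then $0$ or $[1]$, while the right side is a negative multiple of $[1]$.

So let $q\geq5$ and $r\leq3$. The assignment $[d]\mapsto d^3\bmod q$ is a well-defined homomorphism on the additive group generated by the $[d]$. Applied to \eqref{traces} for $r=0,1,2,3$, it shows that $q$ divides, respectively,
\begin{align*}
25806&=2\cdot3\cdot11\cdot17\cdot23,&22440&=2^3\cdot3\cdot5\cdot11\cdot17,\\
13530&=2\cdot3\cdot5\cdot11\cdot41,&2280&=2^3\cdot3\cdot5\cdot19.
\end{align*}
Our choice of $m$ gives $r=5$ for $q\in\{11,17,19,23,41\}$, and $r=0$ for $q=5$. Each case is thus excluded, and the action is free.

A representation of $\SO(3)$ maps the generator of $\pi_1(\SO(3))$ to the class in $\pi_1(\SO(N))=\mathbb Z_2$ given by its number of odd positive weights. This number is $(N-\chi)/4$, where $\chi$ is the trace of a rotation of order two. The orbit map $y\mapsto\rho_1(y)\rho_2(y)^{-1}$ therefore sends the generator to $\frac{N+1}4-\frac{N-3}4=1$, and it is an isomorphism on $\pi_1$. Since $\pi_2(\SO(N))=0$, the homotopy sequence of $\SO(N)\to M$ gives $\pi_1(M)=\pi_2(M)=0$.
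\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{biquot} to the pairs of Lemma \ref{free} with $m$ large. The isometry group of $g$ is compact with trivial Lie algebra, hence finite. It remains to determine the holonomy.

The metric is not symmetric, as it has no Killing fields. It is irreducible, because a Riemannian product carries a nonzero parallel tt-tensor, on which $\Delta_L=0$. It is not Ricci-flat. By Berger's classification \cite[Ch.~10]{Be}, its holonomy is $\SO(n)$ unless it is K\"ahler or quaternion-K\"ahler. The first alternative is ruled out by $b_2(M)=0$, and the second by $n=\frac{N(N-1)}2-3\equiv2\pmod4$.
\end{proof}

\appendix
\section{Appendix}
\subsection{Proofs of general statements}

\begin{proof}[Proof of Lemma \ref{gauge}]
The Lie derivative of a torsion-free connection is $(\Lie_Y\nabla)(U,V)=\nabla^2_{U,V}Y+R(Y,U)V$. Differentiating $W=\tr_g(\nabla^g-\bn)$ along $Y$ therefore gives
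\[JY=[Y,W]-\tr_g(\Lie_Y\nabla^g).\]
The last term is $g$-dual to $\dv_g(\Lie_Yg)-\frac12d\tr_g(\Lie_Yg)$. For $Y=W$ it vanishes by the contracted Bianchi identity, since $\Lie_Wg=2\Ric_g-2g$. Hence $JW=0$, so $W=0$ and $\Ric_g=g$. The same formula now shows that $JY=0$ for every Killing field $Y$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{stabcrit}]
All operators and inner products in this proof refer to $g$. By the variation formula for the Ricci tensor \cite[1.174]{Be} and $W=0$, the tensor $d\Phi_h(v)-(\Delta_L-2)v$ is a Lie derivative of $g$ for every $v$. Suppose that $k$ is divergence-free and $L^2$-orthogonal to $g$, and that $\Delta_Lk=(2+\mu)k$ with $\mu\leq0$. Then $k$ is orthogonal to $\im(d\Phi_h-\mu)+\R g$, so $k=0$. Applied to tt-eigentensors, this proves strict stability.

If $\Delta\varphi=\lambda\varphi$ with $0<\lambda\leq2$, then $k=\nabla^2\varphi+(\lambda-1)\varphi g$ is divergence-free and orthogonal to $g$, and $\Delta_Lk=\lambda k$. So $k=0$, which forces $\lambda=n/(n-1)$ unless $\varphi=0$. By Obata's theorem, $g$ would then be a round sphere. This contradicts the absence of Killing fields.
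\end{proof}

\begin{proof}[Proof of Lemma \ref{moser}]
Let $\chi=n/(n-2)$. For $\Ric_{\bar g}\geq\frac12\bar g$, the Sobolev inequality of S.~Ilias \cite{Il} states that
\[\|\varphi\|^2_{L^{2\chi}}\leq\|\varphi\|_{L^2}^2+\frac{8(n-1)}{n(n-2)}\|d\varphi\|^2_{L^2}.\]
Multiplying the hypothesis by $w^{s-1}$ with $s\geq2$ and integrating gives $\|dw^{s/2}\|^2_{L^2}\leq\Lambda s\|w\|^s_{L^s}$. Hence
\[\|w\|_{L^{s\chi}}\leq(1+\Lambda's/n)^{1/s}\|w\|_{L^s},\qquad\Lambda'=16\Lambda.\]
Iterating along $s_i=2\chi^i$, we obtain
\[\log\frac{\max w}{\|w\|_{L^2}}\leq\sum_{i\geq0}\frac1{s_i}\log\Big(1+\frac{\Lambda's_i}n\Big).\]
At most $n\log n$ indices have $s_i\leq n$, and each contributes at most $\Lambda'/n$. For the others we use $\log(1+x)\leq\sqrt x$ and $\chi^{-1/2}\leq1-1/n$, which bound their total by $\sqrt{\Lambda'}$. So $\max w\leq n^{c/2}\|w\|_{L^2}$ for some $c=c(\Lambda)$. The claim follows from $\|w\|_{L^2}^2\leq\|w\|_{L^1}\max w$.
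\end{proof}

\begin{proof}[Proof of Lemma \ref{maxprinc}]
Put $\Lambda'=7\Lambda^2$ and $\sigma=1/(8\Lambda')$. For $i=0,1,2$, the hypothesis and Young's inequality give
\[g^{ab}\bn^2_{ab}|\bn^iv|^2\geq\tfrac12|\bn^{i+1}v|^2-\Lambda'\Big(\phi^2+\sum_{l\leq i}|\bn^lv|^2\Big).\]
The function $w=|v|^2+\sigma|\bn v|^2+\sigma^2|\bn^2v|^2$ thus satisfies
\[g^{ab}\bn^2_{ab}w\geq\tfrac14\big(|\bn v|^2+\sigma|\bn^2v|^2\big)-2\Lambda'\big(\phi^2+|v|^2\big).\]
At a maximum point of $w$ the left side is nonpositive. Therefore $\max w\leq2(\phi^2+\|v\|_\infty^2)$, which implies the claim.
\end{proof}

\begin{thebibliography}{BWZ}
\footnotesize
\bibitem[An]{An} M.~T.~Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. 73 (2006).
\bibitem[Be]{Be} A.~L.~Besse, \emph{Einstein Manifolds}, Springer, 1987.
\bibitem[Bo]{Bo} C.~B\"ohm, \emph{Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces}, Invent. Math. 134 (1998).
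\bibitem[BWZ]{BWZ} C.~B\"ohm, M.~Wang, W.~Ziller, \emph{A variational approach for compact homogeneous Einstein manifolds}, Geom. Funct. Anal. 14 (2004).
\bibitem[BGK]{BGK} C.~P.~Boyer, K.~Galicki, J.~Koll\'ar, \emph{Einstein metrics on spheres}, Ann. of Math. 162 (2005).
\bibitem[EH]{EH} R.~Emparan, C.~P.~Herzog, \emph{Large $D$ limit of Einstein's equations}, Rev. Mod. Phys. 92 (2020).
\bibitem[Es]{Es} J.-H.~Eschenburg, \emph{New examples of manifolds with strictly positive curvature}, Invent. Math. 66 (1982).
\bibitem[EI]{EI} A.~Eskenazis, P.~Ivanisvili, \emph{Polynomial inequalities on the Hamming cube}, Probab. Theory Related Fields 178 (2020).
\bibitem[FP]{FP} J.~Fine, B.~Premoselli, \emph{Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. 33 (2020).
\bibitem[FH]{FH} L.~Foscolo, M.~Haskins, \emph{New $G_2$-holonomy cones and exotic nearly K\"ahler structures on $S^6$ and $S^3\times S^3$}, Ann. of Math. 185 (2017).
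\bibitem[GG]{GG} J.~Gasqui, H.~Goldschmidt, \emph{Radon transforms and spectral rigidity on the complex quadrics and the real Grassmannians of rank two}, J. Reine Angew. Math. 480 (1996).
\bibitem[GM]{GM} D.~Gromoll, W.~Meyer, \emph{An exotic sphere with nonnegative sectional curvature}, Ann. of Math. 100 (1974).
\bibitem[Il]{Il} S.~Ilias, \emph{Constantes explicites pour les in\'egalit\'es de Sobolev sur les vari\'et\'es riemanniennes compactes}, Ann. Inst. Fourier 33 (1983).
\bibitem[Ko]{Ko} N.~Koiso, \emph{Rigidity and stability of Einstein metrics: the case of compact symmetric spaces}, Osaka J. Math. 17 (1980).
\bibitem[Kr]{Kr} K.~Kr\"oncke, \emph{Stability of Einstein metrics under Ricci flow}, Comm. Anal. Geom. 28 (2020).
\bibitem[Oz]{Oz} T.~Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.
\bibitem[S1]{S1} P.~Schwahn, \emph{Stability of Einstein metrics on symmetric spaces of compact type}, Ann. Global Anal. Geom. 61 (2022).
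\bibitem[S2]{S2} P.~Schwahn, \emph{The Lichnerowicz Laplacian on normal homogeneous spaces}, J. Reine Angew. Math. 814 (2024).
\bibitem[SS]{SS} P.~Schwahn, U.~Semmelmann, \emph{Einstein metrics, their moduli spaces and stability}, arXiv:2507.18463.
\bibitem[SSW]{SSW} P.~Schwahn, U.~Semmelmann, G.~Weingart, \emph{Stability of the non-symmetric space $E_7/\mathrm{PSO}(8)$}, Adv. Math. 432 (2023).
\bibitem[SW]{SW} U.~Semmelmann, G.~Weingart, \emph{Stability of compact symmetric spaces}, J. Geom. Anal. 32 (2022).
\bibitem[Sh]{Sh} W.-X.~Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).
\bibitem[WZ]{WZ} M.~Wang, W.~Ziller, \emph{On normal homogeneous Einstein manifolds}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985).
\bibitem[Ye]{Ye} R.~Ye, \emph{Ricci flow, Einstein metrics and space forms}, Trans. Amer. Math. Soc. 338 (1993).
\end{thebibliography}

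\end{document}
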